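\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\les}{\lesssim}
\newcommand{\tg}{\tilde\gamma}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}
\title[Large-data modified scattering for Vlasov--Hartree]{Large-data modified scattering for the Coulomb Vlasov--Hartree system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Modified scattering for the three-dimensional Vlasov--Hartree system with Coulomb interaction has been known only near vacuum. For repulsive interactions and regular localized data of any size, we prove that the bosonic wave scatters in $L^2$ after a logarithmic phase correction, and that the fermionic distribution converges locally along logarithmically corrected characteristics. The limit accounts for all fermions, except possibly those whose asymptotic velocities lie in a set of Hausdorff dimension at most one. For couplings of arbitrary signs we obtain uniform convergence, with rates and with no exceptional set, as soon as one of the two masses is small. The same holds for spherically symmetric data of any size when the fermions are repelled. The method also gives large-data modified scattering for the defocusing Coulomb Hartree equation. The main tools are the pseudo-conformal dissipation and Hardy inequalities for superharmonic functions.
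\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns large solutions of the Vlasov--Hartree system
\begin{subequations}\label{main}
\begin{align}
&\partial_tf+v\cdot\nabla_xf+F\cdot\nabla_vf=0,\qquad F=-\lambda\nabla V*|u|^2,\label{vlasov}\\
&i\partial_tu-\Delta u=\phi u,\qquad \phi=-\kappa V*\rho,\qquad \rho=\int_{\R^3}f^2\,dv,\label{hartree}
\end{align}
\end{subequations}
where $x,v\in\R^3$, $V(x)=|x|^{-1}$ and $\lambda,\kappa\in\R$. The square of the real function $f$ is the phase-space density of a Fermi gas, and $u$ is the wave function of a Bose condensate. The masses $\|f\|_{L^2}^2$ and $\|u\|_{L^2}^2$ are conserved. If $\lambda\kappa\ne0$, so is the energy
\begin{equation}\label{energy}
\frac1{2\lambda}\iint|v|^2f^2\,dxdv+\frac1\kappa\int|\nabla u|^2dx+\int(V*\rho)|u|^2dx .
\end{equation}
Huang and Xie \cite[Theorem 1]{HX} proved modified scattering when both species are small. Our aim is to remove or relax this smallness.

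\subsection{Physical origin and signs}
The model was derived from many-body dynamics by C\'ardenas, Miller and Pavlovi\'c \cite{CMP}. Since $i\partial_t\bar u=-\Delta\bar u+\kappa(V*\rho)\bar u$, the bosons are repelled when $\kappa>0$. The fermions are repelled when $\lambda>0$. We keep two constants because two conventions are in use. The system in \cite{HX} is \eqref{main} with $\kappa=-\lambda$, and its energy is indefinite. The convention of \cite{Cav1,Cav2,HX2}, in which action equals reaction, corresponds to $\lambda\kappa>0$ after a conjugation and a dilation. We call the case $\lambda,\kappa>0$ \emph{repulsive}.

\subsection{Main results}
We always assume that $f_0\in C^1_{x,v}$ and that, for some finite $A>0$,
\begin{equation}\label{data}
\|u_0\|_{H^1}+\|xu_0\|_{L^2}+\|\la x\ra^4\la v\ra^4f_0\|_{L^\infty}+\|\nabla_{x,v}f_0\|_{L^2\cap L^\infty}\le A .
\end{equation}
To a finite measure $\rho_\infty$ and a function $h_\infty\in L^2$ we associate the locally integrable fields
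\begin{equation}\label{fields}
\phi_\infty:=-\kappa V*\rho_\infty,\qquad F_\infty:=-\lambda\nabla V*|h_\infty|^2,
\end{equation}
and the functions
\begin{align}
u_{\rm as}(t,x)&:=t^{-3/2}e^{-i|x|^2/(4t)}e^{-i\log(t)\phi_\infty(x/t)}h_\infty(x/t),\label{uas}\\
\tg(t,x,v)&:=f\big(t,x+tv-\log(t)F_\infty(v),v\big).\label{tg}
\end{align}
The first theorem assumes neither smallness nor symmetry.

\begin{theorem}[Large-data modified scattering]\label{thm:large}
Let $\lambda,\kappa>0$ and assume \eqref{data}. Then \eqref{main} has a unique global strong solution, and $\int_0^\infty\|F(t)\|_{L^\infty}dt<\infty$. As $t\to\infty$, the density $t^3\rho(t,t\,\cdot)$ converges weakly to a measure $\rho_\infty$ of mass $\|f_0\|_{L^2}^2$ without atoms. There exist $h_\infty\in L^2(\R^3)$ and $f_\infty\in L^2\cap L^\infty(\R^6)$ such that
\begin{gather}
\|u(t)-u_{\rm as}(t)\|_{L^2}\to0,\label{T1u}\\
\tg(t)\to f_\infty\quad\text{in }L^k_{\rm loc}(\R^6),\qquad1\le k<\infty.\label{T1f}
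\end{gather}
Moreover,
\begin{equation}\label{T1rho}
\rho_\infty=\Big(\int f_\infty^2(x,v)\,dx\Big)dv+\rho_\infty|_{\cS},\qquad \cS:=\{V*\rho_\infty=\infty\}.
\end{equation}
The convergence \eqref{T1f} holds in $L^2(\R^6)$ if and only if $\rho_\infty(\cS)=0$.
\end{theorem}

The set $\cS$ is polar, so it has Newtonian capacity zero and Hausdorff dimension at most one \cite{Landkof}. We have not been able to show that $\rho_\infty(\cS)=0$ for all data, and Theorem \ref{thm:large} gives no rate. Both limitations disappear in the next result, which covers both sign conventions.

\begin{theorem}[Uniform modified scattering]\label{thm:uniform}
For all $\lambda,\kappa\in\R$ and $A>0$ there is $\varepsilon=\varepsilon(A,\lambda,\kappa)>0$ with the following property. Assume \eqref{data}, $|x|^2u_0\in L^2$, and one of the conditions
\begin{enumerate}
\item[(a)] $\|u_0\|_{L^2}\|f_0\|_{L^2}\le\varepsilon$;
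\item[(b)] $\lambda\ge0$, and $u_0(Ox)=u_0(x)$, $f_0(Ox,Ov)=f_0(x,v)$ for all $O\in SO(3)$.
\end{enumerate}
Then \eqref{main} has a unique global strong solution. There exist $h_\infty\in H^1\cap L^\infty$ and $f_\infty\in L^2\cap L^\infty$ such that, with $\rho_\infty(v)=\int f_\infty^2(x,v)dx$, for every $\delta>0$ and $t\ge1$,
\begin{equation}\label{T2}
\|\tg(t)-f_\infty\|_{L^\infty_{x,v}}\les_\delta t^{-\frac12+\delta},\qquad
\|u(t)-u_{\rm as}(t)\|_{L^\infty_x}\les_\delta t^{-\frac74+\delta}.
\end{equation}
\end{theorem}

Case (a) with $\kappa=-\lambda$ and $A=1$ contains \cite[Theorem 1]{HX}. In general it allows either species to be arbitrarily large, and only the mass of the other has to be small. The assumption of \cite{HX} on $|x|\nabla_{x,v}f_0$ is not needed.

The proof of \eqref{T1u} also applies to the Hartree equation.

\begin{theorem}[Defocusing Hartree equation]\label{thm:hartree}
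Let $\kappa>0$, $u_0\in H^1$ and $xu_0\in L^2$. Let $u$ be the global solution of $i\partial_tu-\Delta u=-\kappa(V*|u|^2)u$ with $u(0)=u_0$. Then \eqref{T1u} holds for some $h_\infty\in L^2$, with $\rho_\infty=|h_\infty|^2$.
\end{theorem}

\subsection{Previous work}
After \cite{HX}, Cavanagh \cite{Cav2} proved Coulomb modified scattering for small data with no derivatives on $f_0$, and remarked that a priori decay could replace smallness. Huang and Xie \cite{HX2} treated small data for the potentials $|x|^{-\alpha}$, $0<\alpha\le\frac12$. The closest large-data work is \cite{Cav1}. There Cavanagh proves global existence and the pseudo-conformal identity for the system. In the repulsive case he deduces $\|u(t)\|_{L^6}\les t^{-1/2}$, $\|\rho(t)\|_{L^{5/3}}\les t^{-3/5}$ and a bound $\log^2t$ for the velocity support. By Theorem \ref{thm:large}, velocities in fact change by a bounded amount.

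For the Coulomb Hartree equation, small-data modified scattering is due to Hayashi and Naumkin \cite{HN}; see \cite{KP}, and \cite{PX} for a physical-space proof with nearly critical weights. For large defocusing data, Hayashi and Ozawa \cite{HO} obtained decay slower than the linear rate. We know of no earlier asymptotic formula valid for all such data. For Vlasov--Poisson, modified scattering is known for small data \cite{CK,IPWW} and for spherically symmetric plasmas \cite{Pan}, whose decay goes back to Horst \cite{Horst}.

\subsection{Ideas of the proof}
We work along the rays $x=ty$, as in \cite{HX,HX2,PX}. In these variables the pseudo-conformal identity \cite{GV,IR,Per,Cav1} shows that the kinetic energy $K$ satisfies $K\les t$ and $\int^\infty t^{-2}K\,dt<\infty$. This is far weaker than the logarithmic bounds available for small data.

\medskip
\paragraph{\bf The bosons}
Tsutsumi and Yajima \cite{TY} proved short-range scattering by testing the equation against the solution at an earlier time. In the long-range case the test function must carry the nonlinear phase, and we have no useful uniform bound on the gradient of that phase. Our observation is that the phase is a positive superharmonic function, so its logarithmic gradient obeys a Hardy inequality with a universal constant. A second superharmonic function removes the region where the phase is large.

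\medskip
\paragraph{\bf The fermions}
A trajectory with limiting velocity $v$ stays within $t^{1/2}$ of the ray $x=tv$. We show that the rescaled force converges in this neighborhood for Lebesgue almost every $v$. Trajectories are then compared in measure, in the spirit of Crippa and De Lellis \cite{CDL}. It remains to see which fermions have such good velocities. For this we assign a stopping scale to each trajectory and use a trace inequality of Maz'ya--Verbitsky type \cite{MV}. The outcome is that $\rho_\infty$ is absolutely continuous outside $\cS$. The boundary value problem used in that step is familiar from classical scattering theory \cite{DG}.

\medskip
\paragraph{\bf Uniform convergence}
In both cases of Theorem \ref{thm:uniform} we bound the fermionic mass of small balls without differentiating the flow. This gives $\|\nabla\phi\|_{L^\infty}\les t^{-2}$, and no smallness is needed from then on.

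\subsection{Organization of the paper}
Section \ref{sec:pre} contains the Hardy inequalities and the local theory. Sections \ref{sec:rep} and \ref{sec:scat} treat the repulsive case and prove Theorems \ref{thm:large} and \ref{thm:hartree}. Sections \ref{sec:dec} and \ref{sec:unif} prove Theorem \ref{thm:uniform}.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
We write $\|\cdot\|_k$ for the $L^k$ norm, $B(y,r)$ for a ball, and $I\sigma:=|\cdot|^{-2}*\sigma$. Unless stated otherwise, implicit constants may depend on $\lambda$, $\kappa$ and the data. The notation $a\lessapprox b$ means $a\le C\log^C(2+t)\,b$ for some $C$. We set $F_\infty=0$ on the null set where its defining integral does not converge absolutely.

\subsection{Hardy inequalities and the Coulomb kernel}
The first three statements below are classical, and the fourth is a case of the trace inequalities in \cite{MV}. We include the short proofs.

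\begin{lemma}\label{lem:hardy}
Let $w\in H^1(\R^3)$.
\begin{enumerate}
\item For all $y,y'$ and $R>0$, we have $\big\|w/|\cdot-y'|\big\|_2\le2\|\nabla w\|_2$ and
\[
\int_{B(y,3R)}\frac{|w(\xi)|^2}{|\xi-y'|^2}\,d\xi\les\int_{B(y,4R)}\big(|\nabla w|^2+R^{-2}|w|^2\big).
\]
\item If $0\le\sigma\in L^1\cap L^3$ and $U=V*\sigma$, then $\|w\nabla U/U\|_2\le2\|\nabla w\|_2$. (If $\sigma=0$, we read $\nabla U/U$ as $0$.)
\item If $\sigma\ge0$ is measurable, then $4\pi\int\sigma|w|^2\le\|V*\sigma\|_\infty\|\nabla w\|_2^2$.
\item If $\nu$ is a positive measure with $V*\nu\le L$ everywhere, then $\|w\,I\nu\|_2\les L\|\nabla w\|_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is the usual Hardy inequality, applied to $w$ and to a cutoff of $w$. For the rest we may take $w\in C_c^\infty$. If $\sigma\neq0$ is as in (2), then $U\in W^{2,3}_{\rm loc}$ is continuous and positive. Integrating $-\nabla\cdot(\nabla U/U)$ against $|w|^2$ gives
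\[
4\pi\int\frac\sigma U|w|^2+\Big\|w\frac{\nabla U}U\Big\|_2^2\le2\Big\|w\frac{\nabla U}U\Big\|_2\|\nabla w\|_2 .
\]
This proves (2), and also (3) for such $\sigma$. Monotone convergence gives (3) in general.

For (4) we claim that
\[
\int\frac{d\xi}{|\xi-y|\,|\xi-a|^2|\xi-b|^2}\les\frac1{|a-b|}\Big(\frac1{|y-a|}+\frac1{|y-b|}\Big).
\]
By symmetry it suffices to integrate over $|\xi-a|\le|\xi-b|$, where $3|\xi-b|\ge|\xi-a|+|a-b|$. The function $|\xi-a|^{-2}(|\xi-a|+|a-b|)^{-2}$ is radial about $a$ and has integral $4\pi/|a-b|$. Newton's theorem therefore gives the claim. Integrating the claim against $d\nu(a)d\nu(b)$ yields $V*(I\nu)^2\les L^2$, and (3) applies.
\end{proof}

An $H^1$ bound does not make the force Lipschitz. As a substitute for its gradient at scale $\varrho>0$ we use
\[
a_\varrho[w](y):=\int\Big(\frac{|\nabla w(\xi)|^2}{|y-\xi|+\varrho}+\frac{|w(\xi)||\nabla w(\xi)|}{(|y-\xi|+\varrho)^2}\Big)d\xi .
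\]

\begin{lemma}\label{lem:force}
Let $w\in H^1$ and $H=\nabla V*|w|^2$. For all $y,y'$ and $\varrho>0$,
\begin{align}
|H(y)-H(y')|&\le|y-y'|\big(I(|w||\nabla w|)(y)+I(|w||\nabla w|)(y')\big),\label{lip0}\\
|H(y)-H(y')|&\les(|y-y'|+\varrho)\,a_\varrho[w](y).\label{lip1}
\end{align}
Let $y(z)\in\R^3$ and $\varrho(z)>0$ be measurable functions on a finite measure space $(\cA,\mu)$. Then
\begin{equation}\label{trace}
\int_\cA a_{\varrho(z)}[w](y(z))\,d\mu\les\|\nabla w\|_2^2\,\sup_{\xi}\int_\cA\frac{d\mu}{|\xi-y(z)|+\varrho(z)} .
\end{equation}
The implicit constants are absolute.
\end{lemma}
\begin{proof}
By Hardy's inequality and density, $H$ is continuous and $H=V*\nabla|w|^2$ everywhere. Thus \eqref{lip0} follows from $|V(a)-V(b)|\le\frac12|a-b|(|a|^{-2}+|b|^{-2})$.

Let $R=|y-y'|+\varrho$. Outside $B(y,3R)$ we have $|V(y-\xi)-V(y'-\xi)|\les R(|y-\xi|+R)^{-2}$. By Lemma \ref{lem:hardy}(1), the ball $B(y,3R)$ contributes at most $C\int_{B(y,4R)}(|\nabla w|^2+R^{-2}|w|^2)$. Now $|w|^2\les I(|w||\nabla w|)$ almost everywhere, and
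\begin{equation}\label{avg}
R^{-3}\int_{B(y,R)}|\eta-\xi|^{-k}d\eta\simeq(|y-\xi|+R)^{-k},\qquad k=1,2 .
\end{equation}
Hence $|H(y)-H(y')|\les Ra_R[w](y)\le Ra_\varrho[w](y)$.

Let $L$ be the supremum in \eqref{trace}. Define $\nu$ by spreading the mass of each $z$ uniformly over $B(y(z),\varrho(z))$. By \eqref{avg}, $V*\nu\les L$, and the left side of \eqref{trace} is at most $L\|\nabla w\|_2^2+C\int|w||\nabla w|\,I\nu$. Lemma \ref{lem:hardy}(4) finishes the proof.
\end{proof}

\subsection{Local theory and Galilean vector fields}
We use \cite[Proposition 3.1]{HX} and the continuation criterion that follows it. If $u_0\in H^1$, $f_0\in C^1$, $\la x,v\ra^4f_0\in L^\infty$ and $\nabla f_0\in L^2\cap L^\infty$, there is a unique local strong solution
\[
u\in C_tH^1\cap L^{8/3}_tW^{1,4},\qquad f\in C^1_{t,x,v}.
\]
It can be continued as long as the same norms of $u(t)$ and $f(t,x+tv,v)$ remain bounded. The statement there has $\kappa=-\lambda$, but the proof is a Picard iteration that uses only the size of the coupling constants.

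\emph{A bound on $\|\nabla u\|_2$ suffices for continuation.} Indeed, on a bounded interval it controls $\|F\|_\infty$ by Hardy's inequality. This controls the weighted norm of $f$, hence $\|\rho\|_{L^1\cap L^\infty}$ and $\|\phi\|_{W^{1,\infty}}$. The Strichartz estimates then bound $u$ in $L_t^{8/3}W^{1,4}$. Since $\|\nabla F\|_\infty\les\|u\|^2_{W^{1,4}}$, Gr\"onwall's inequality bounds $\nabla f$.

The vector field $G=ix+2t\nabla$ commutes with $i\partial_t-\Delta$. The standard energy estimates, as in \cite[Section 3]{HX}, give
\begin{equation}\label{G1}
\frac d{dt}\big(\|\nabla u\|_2+\|Gu\|_2\big)\le(1+2t)\|\nabla\phi\|_\infty\|u_0\|_2
\end{equation}
and, if $|x|^2u_0\in L^2$,
\begin{equation}\label{G2}
\frac d{dt}\|G^2u\|_2\les t\|\nabla\phi\|_\infty\|Gu\|_2+t^2\|\rho\|_3\|u\|_6 .
\end{equation}
For $t>0$ set
\begin{gather*}
g(t,y):=t^{3/2}e^{it|y|^2/4}u(t,ty),\qquad n:=|g|^2,\qquad m(t,y):=t^3\rho(t,ty),\\
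\varphi:=V*m,\qquad \cF(t,y):=t^2F(t,ty)=-\lambda(\nabla V*n)(t,y).
\end{gather*}
Then $g\in C_tH^1$, $\|\nabla^jg\|_2=2^{-j}\|G^ju\|_2$, and
\begin{equation}\label{geq}
\partial_tg=-it^{-2}\Delta g+i\kappa t^{-1}\varphi g,\qquad \partial_tn=2t^{-2}\nabla\cdot\Im(\bar g\nabla g).
\end{equation}
Hardy's inequality, applied to $u$ and to $g$, gives
\begin{equation}\label{Fbound}
\|F(t)\|_\infty\le4|\lambda|\min\big\{\|\nabla u\|_2^2,\ t^{-2}\|\nabla g\|_2^2\big\}.
\end{equation}
As in \cite{HX}, the phase and the renormalized profile are
\begin{equation}\label{h}
\theta(t):=\int_1^t\varphi(\tau)\frac{d\tau}\tau,\qquad h:=e^{-i\kappa\theta}g .
\end{equation}

\subsection{Hamiltonian transport}
Let $X(t)=X(t;z)$ solve $\ddot X=F(t,X)$ with $(X,\dot X)(0)=z=(x_0,v_0)$, and let $d\mu:=f_0^2(z)dz$. The variables $q:=X/t$ and $p:=t\dot X-X$ satisfy
\begin{equation}\label{char}
\dot q=t^{-2}p,\qquad\dot p=t^{-1}\cF(t,q).
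\end{equation}
At each time, the maps $z\mapsto(q,p)$ and $z\mapsto(p,\dot X)$ preserve Lebesgue measure. The image of $\mu$ under $q(t)$ is $m(t,y)dy$.

For $\tau\ge1$ and $(x,v)\in\R^6$, let $(q_\tau,p_\tau)$ be the solution of \eqref{char} with
\begin{equation}\label{terminal}
p_\tau(\tau)=\log(\tau)F_\infty(v)-x,\qquad q_\tau(\tau)=v-p_\tau(\tau)/\tau .
\end{equation}
The map $(x,v)\mapsto(q_\tau(t),p_\tau(t))$ preserves Lebesgue measure, because measurable shears do. For every $T\ge1$,
\begin{equation}\label{pullback}
\tg(\tau,x,v)=f\big(T,\,Tq_\tau(T),\,q_\tau(T)+p_\tau(T)/T\big).
\end{equation}

\begin{lemma}\label{lem:compare}
Let $1\le T\le\tau$ and $0<b<1$. Let $(\delta q,\delta p)$ be the difference of two solutions $(q,p)$, $(q',p')$ of \eqref{char}. If $|\cF(t,q)-\cF(t,q')|\le c(t)|\delta q|$ on $[T,\tau]$, then
\[
|\delta q(T)|+|\delta p(T)|\le2\big(\tau^b|\delta q(\tau)|+|\delta p(\tau)|\big)\exp\int_T^\tau t^{-1-b}c(t)\,dt .
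\]
\end{lemma}
\begin{proof}
Let $Y(t)=\tau^b|\delta q(\tau)|+|\delta p(\tau)|+\int_t^\tau c|\delta q|\,ds/s$. Then $\tau^b|\delta q(\tau)|+\sup_{[t,\tau]}|\delta p|\le Y(t)$, so
\[
|\delta q(t)|\le|\delta q(\tau)|+t^{-1}\sup_{[t,\tau]}|\delta p|\le t^{-b}Y(t).
\]
Thus $-Y'\le t^{-1-b}cY$, and Gr\"onwall's inequality applies.
\end{proof}

\section{Global well-posedness and decay estimates in the repulsive case}\label{sec:rep}
In this section and the next, $\lambda,\kappa>0$. The energy \eqref{energy} bounds $\|\nabla u\|_2$, so the solution is global. For $t,T\ge1$ define
\[
K(t):=\frac1{2\lambda}\int|p|^2d\mu+\frac1\kappa\|\nabla g\|_2^2,\qquad P(t):=\int\varphi n\,dy,\qquad D(T):=\int_T^\infty\frac{K(t)}{t^2}\,dt .
\]
By \eqref{data}, $K(t)$ and $P(t)$ are finite. The next statement is the pseudo-conformal identity of \cite{Cav1}, with the dissipation term retained.

\begin{proposition}\label{prop:conformal}
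We have $K(t)\les t$, $P(t)\les1$ and $D(1)<\infty$.
\end{proposition}
\begin{proof}
Note that $P=\int(V*n)(t,q)\,d\mu$. By \eqref{geq} and \eqref{char},
\[
tK'=\frac1\lambda\int p\cdot\cF(t,q)\,d\mu+2\int\nabla\varphi\cdot\Im(\bar g\nabla g)\,dy=-t^2P' .
\]
The computation is justified because $g\in H^1$ and $\varphi,V*n\in W^{1,\infty}$, locally uniformly in time. Hence $(K/t+P)'=-K/t^2$. Since $K,P\ge0$, the result follows.
\end{proof}

By \eqref{Fbound}, $\int_0^\infty\|F\|_\infty dt<\infty$. So $v_\infty(z):=\lim\dot X(t;z)$ exists for every $z$, and $q(t)\to v_\infty$. Let $\rho_\infty$ be the image of $\mu$ under $v_\infty$, and put $\varphi_\infty:=V*\rho_\infty$. Then $m(t)$ converges weakly to $\rho_\infty$.

\begin{corollary}\label{cor:vel}
We have $t^{1/2}|q(t)-v_\infty|\to0$, both $\mu$-almost everywhere and in $L^2(\mu)$. The measure $\rho_\infty$ has no atoms. For every ball $B$,
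\begin{equation}\label{phiconv}
\|\varphi(t)-\varphi_\infty\|_{L^1(B)}\les_B t^{-1/2}.
\end{equation}
\end{corollary}
\begin{proof}
By \eqref{char} and Cauchy--Schwarz, $t|q(t)-v_\infty|^2\le\int_t^\infty\tau^{-2}|p|^2d\tau$. The right side decreases in $t$, and its $\mu$-integral is at most $2\lambda D(t)$. This proves the first claim. Estimate \eqref{phiconv} follows, since $\|V(\cdot-a)-V(\cdot-b)\|_{L^1(B)}\les_B|a-b|$. Finally, volume preservation and $K\les t$ give, for all $y$ and $\eta,R>0$,
\[
\rho_\infty(\{y\})\le\limsup_{t\to\infty}\Big(\mu\big\{|q-y|\le\eta t^{-\frac12},\ |p|\le Rt^{\frac12}\big\}+\mu\big\{|p|>Rt^{\frac12}\big\}\Big)\les(\eta R)^3+R^{-2}.
\]
Let $\eta\to0$ and then $R\to\infty$.
\end{proof}

\section{Modified scattering in the repulsive case}\label{sec:scat}
\subsection{Asymptotics of \eqref{hartree}}
The next proposition uses no equation for $m$.

\begin{proposition}\label{prop:h}
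Let $m\ge0$ and $\varphi=V*m$ be bounded in $L^1\cap L^3$ and $W^{1,\infty}$ respectively, locally uniformly in $t\ge1$. Let $g\in C([1,\infty);H^1)$ solve \eqref{geq}, and suppose that
\[
\|\nabla g(t)\|_2^2\les t,\qquad\int\varphi|g|^2dy\les1,\qquad D_g(T):=\int_T^\infty t^{-2}\|\nabla g\|_2^2\,dt<\infty .
\]
Then the profile $h$ in \eqref{h} converges in $L^2$ as $t\to\infty$.
\end{proposition}
\begin{proof}
Fix $1\le T<T'$ and $L\ge1$. The constants below do not depend on them. For $t\in[T,T']$ put
\[
\Theta(t):=\int_T^t\varphi(\tau)\frac{d\tau}\tau,\qquad U(t):=\int_t^{T'}\Big(\frac T\tau\Big)^{1/4}\varphi(\tau)\frac{d\tau}\tau,\qquad\chi:=\frac{L}{L+U(T)}\,g(T).
\]
Both $\Theta(t)$ and $U(t)$ are potentials of nonnegative functions in $L^1\cap L^3$, so Lemma \ref{lem:hardy}(2) applies to them. Moreover,
\begin{equation}\label{ThetaU}
\Theta(t)\le(t/T)^{1/4}U(T),\qquad\Big|\nabla\frac U{L+U}\Big|\le\frac{|\nabla U|}{4U}.
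\end{equation}

We first show that $\chi$ is close to $g(T)$. Let $N(t)=\int\frac{U(t)}{L+U(t)}\,n(t)\,dy$, so that $N(T')=0$. The continuity equation in \eqref{geq}, together with \eqref{ThetaU} and Lemma \ref{lem:hardy}(2), gives
\[
-N'(t)\le\frac1{Lt}\Big(\frac Tt\Big)^{1/4}\int\varphi n\,dy+t^{-2}\|\nabla g\|_2^2 .
\]
Therefore
\begin{equation}\label{cutoff}
\|g(T)-\chi\|_2^2\le N(T)\les L^{-1}+D_g(T).
\end{equation}

Next we test the equation against $w(t):=e^{i\kappa\Theta(t)}\chi$. By \eqref{ThetaU},
\[
|\nabla w(t)|\le|\nabla g(T)|+|g(T)|\frac{|\nabla U(T)|}{4U(T)}+|\kappa|L\Big(\frac tT\Big)^{1/4}|g(T)|\frac{|\nabla\Theta(t)|}{\Theta(t)} .
\]
Lemma \ref{lem:hardy}(2) gives $\|\nabla w(t)\|_2\les L(t/T)^{1/4}\|\nabla g(T)\|_2\les L(tT)^{1/4}$. In the derivative of $\la g,w\ra_{L^2}$ the potential terms cancel, which leaves $it^{-2}\la\nabla g,\nabla w\ra$. By Cauchy--Schwarz in time,
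\begin{equation}\label{pairing}
\big|\la g(T'),w(T')\ra-\la g(T),\chi\ra\big|\les LT^{1/4}\int_T^\infty t^{-7/4}\|\nabla g\|_2\,dt\les LD_g(T)^{1/2}.
\end{equation}

Finally, $\la h(T'),h(T)\ra=\la g(T'),e^{i\kappa\Theta(T')}g(T)\ra$, and $\|h\|_2=\|g\|_2$ is constant. So \eqref{cutoff} and \eqref{pairing} yield
\[
\|h(T')-h(T)\|_2^2=2\|g(T)\|_2^2-2\Re\la h(T'),h(T)\ra\les L^{-1/2}+LD_g(T)^{1/2}.
\]
Letting $T\to\infty$ and then $L\to\infty$ shows that $h$ is Cauchy.
\end{proof}

\begin{proof}[Proof of \eqref{T1u}]
By Propositions \ref{prop:conformal} and \ref{prop:h}, $h(t)$ converges in $L^2$ to some $h_+$. By \eqref{phiconv}, the integral $\ell:=\int_1^\infty(\varphi(t)-\varphi_\infty)\,dt/t$ converges absolutely almost everywhere. Hence $\theta(t)-\log(t)\varphi_\infty\to\ell$ almost everywhere. Dominated convergence gives
\[
e^{-i\kappa\log(t)\varphi_\infty}g(t)\to h_\infty:=e^{i\kappa\ell}h_+\quad\text{in }L^2,
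\]
which is \eqref{T1u}.
\end{proof}

Put $n_\infty:=|h_+|^2=|h_\infty|^2$. Then $n(t)\to n_\infty$ in $L^1$. For bounded Lipschitz $\zeta$, the continuity equation gives
\begin{equation}\label{nconv}
\Big|\int\zeta\,(n(t)-n_\infty)\,dy\Big|\les\|\nabla\zeta\|_\infty\int_t^\infty\tau^{-2}\|\nabla g\|_2\,d\tau\les t^{-1/2}\|\nabla\zeta\|_\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:hartree}]
The solution is global, with $u\in C_tH^1$ and $xu\in C_tL^2$ \cite{GV}. Its profile solves \eqref{geq} with $m=n$. The proof of Proposition \ref{prop:conformal} applies with $K=\kappa^{-1}\|\nabla g\|_2^2$ and $P=\frac12\int\varphi n$. By the Sobolev and Hardy inequalities, all hypotheses of Proposition \ref{prop:h} hold. So $h$ converges, and \eqref{nconv} is valid. Take $\zeta=V*\zeta_0$ there, with $|\zeta_0|\le1$ supported in $B$. This gives \eqref{phiconv} with $\varphi_\infty=V*n_\infty$, and we conclude as in the proof of \eqref{T1u}.
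\end{proof}

\subsection{The distribution of asymptotic velocities}
We return to the coupled system.

\begin{proposition}\label{prop:ac}
The restriction of $\rho_\infty$ to $\R^3\setminus\cS$ is absolutely continuous.
\end{proposition}
\begin{proof}
Fix $L,T\ge1$, and let
\[
\cA:=\big\{z:\ \varphi_\infty(v_\infty(z))\le L,\ \ |q(T;z)-v_\infty(z)|\le1\big\}.
\]
Put $s_0=1/T$ and $\beta=10T$. Let $Q(s;z)=q(1/s;z)$ for $0<s\le s_0$, and $Q(0;z)=v_\infty(z)$. Then $Q$ is continuous on $[0,s_0]$, and for $s>0$,
\[
Q'=-p(1/s),\qquad Q''=s^{-1}\cF(1/s,Q).
\]

\emph{Step 1: the stopping scale.} For $\varrho\ge0$ define
\[
\alpha_\varrho(s;z):=C_1\,a_{\varrho+\beta s}[g(1/s)](Q(s;z)),\qquad J_\varrho(z):=\int_0^{s_0}\alpha_\varrho(s;z)\,ds,
\]
where $C_1$ is $\lambda$ times the constant in \eqref{lip1}. Note that $\int_0^{s_0}\|\nabla g(1/s)\|_2^2ds\le\kappa D(T)$. Hence $J_\varrho(z)$ is finite, continuous and nonincreasing for $\varrho>0$. It tends to $0$ as $\varrho\to\infty$ and to $J_0(z)$ as $\varrho\to0$. Let
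\[
\varrho(z):=\inf\{\varrho>0:\ J_\varrho(z)\le1/5\}.
\]
This function is measurable. We have $J_{\varrho(z)}(z)\le1/5$, with equality if $\varrho(z)>0$.

\emph{Step 2: comparison of two trajectories.} Let $z,z'\in\cA$ and $d(s)=Q(s;z)-Q(s;z')$. We claim that
\begin{equation}\label{twopoint}
|d(s)-d(0)|\le\tfrac12\big(|d(0)|+\varrho(z)+\beta s\big),\qquad0\le s\le s_0 .
\end{equation}
By \eqref{lip1}, for every $\varrho\ge0$,
\begin{equation}\label{dpp}
|d''(s)|\le s^{-1}\alpha_\varrho(s;z)\big(|d(s)|+\varrho+\beta s\big).
\end{equation}
Take $\varrho>\varrho(z)$. Set $e(s)=|d(0)|+\varrho+\beta s$ and $M=\sup_s|d(s)-d(0)|/e(s)$, which is finite. For $0<s_1<s_0$, the Dirichlet Green function of $[s_1,s_0]$ is at most $\min(s,\sigma)$. Letting $s_1\to0$, we get
\[
|d(s)-d(0)|\le\frac s{s_0}|d(s_0)-d(0)|+\int_0^{s_0}\min(s,\sigma)|d''(\sigma)|\,d\sigma .
\]
The first term is at most $2s/s_0\le e(s)/5$. Since $\min(s,\sigma)\sigma^{-1}e(\sigma)\le e(s)$, the second is at most $(M+1)e(s)/5$. Thus $M\le(M+2)/5$, that is, $M\le1/2$. Letting $\varrho\downarrow\varrho(z)$ proves \eqref{twopoint}.

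\emph{Step 3: few trajectories have a positive stopping scale.} Fix $s\in(0,s_0]$ and $\xi\in\R^3$, and let
\[
r(z):=|\xi-Q(s;z)|+\varrho(z)+\beta s\ge\beta s .
\]
Choose $z\in\cA$ with $r(z)\le2\inf_\cA r$. By \eqref{twopoint}, every $z'\in\cA$ satisfies
\[
|v_\infty(z)-v_\infty(z')|\le2|d(s)|+\varrho(z)+\beta s\le2r(z)+2r(z')\le6r(z').
\]
Hence $\int_\cA r^{-1}d\mu\le6\varphi_\infty(v_\infty(z))\le6L$. We now apply \eqref{trace} for each $s$, with the scales $\varrho(z)+\beta s$:
\begin{equation}\label{bad}
\tfrac15\,\mu\{z\in\cA:\varrho(z)>0\}\le\int_\cA J_{\varrho(z)}(z)\,d\mu\les L\int_0^{s_0}\|\nabla g(1/s)\|_2^2\,ds\les LD(T).
\end{equation}
The constant is independent of $L$ and $T$.

\emph{Step 4: the other trajectories have a bounded limiting density.} Let $\cA_0=\{z\in\cA:\varrho(z)=0\}$. Suppose that $z,z'\in\cA_0$ and $|d(0)|\le s$, where $0<s\le s_0/2$. By \eqref{twopoint}, $|d|\les_Ts$ on $[s,2s]$. By \eqref{dpp} with $\varrho=0$,
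\[
|d'(s)|\le\frac{|d(2s)-d(s)|}s+\int_s^{2s}|d''|\les_T1 .
\]
For fixed $z$, all such $z'$ therefore lie, at time $1/s$, in a set of $(q,p)$-volume $O_T(s^3)$. Since $f_0$ is bounded, their $\mu$-measure is $O_T(s^3)$. It follows that the image of $\mu|_{\cA_0}$ under $v_\infty$ has bounded density.

Now let $Z$ be a Borel set of Lebesgue measure zero. By Step 4 and \eqref{bad},
\[
\rho_\infty\big(Z\cap\{\varphi_\infty\le L\}\big)\le\mu\{|q(T)-v_\infty|>1\}+CLD(T).
\]
Let $T\to\infty$ and then $L\to\infty$.
\end{proof}

\subsection{Asymptotics of \eqref{vlasov}}
We first show that the force converges near almost every ray. Let
\[
\omega(t,y):=\sup_{|y'-y|\le t^{-1/2}}|\cF(t,y')-F_\infty(y)|,\qquad\Omega(y):=|F_\infty(y)|+\int_1^\infty\omega(t,y)\frac{dt}t .
\]

\begin{lemma}\label{lem:omega}
For every ball $B$, $\|\omega(t)\|_{L^1(B)}\les_Bt^{-1/2}\log(2+t)$. In particular, $\Omega<\infty$ Lebesgue almost everywhere.
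\end{lemma}
\begin{proof}
Let $r=t^{-1/2}$. Using a smooth cutoff, write $-\lambda\nabla V=k_0+k_1$. Here $k_0$ is supported in $B(0,2r)$ with $|k_0(\xi)|\les|\xi|^{-2}$, while $k_1$ is smooth and bounded with $|\nabla k_1(\xi)|\les(|\xi|+r)^{-3}$.

We have $\|k_0*n_\infty\|_1\les r$. By Lemma \ref{lem:hardy}(1),
\[
\sup_{|y'-y|\le r}|k_0*n(y')|\les\int_{B(y,4r)}\big(|\nabla g|^2+r^{-2}|g|^2\big).
\]
The integral of the right side in $y$ is $O(r^3t+r)=O(r)$.

For $k_1$ we use $\sup_a\int_B(|y-a|+r)^{-3}dy\les_B\log(2+t)$. The oscillation of $k_1*n$ on $B(y,r)$ is at most $Cr\,\big((|\cdot|+r)^{-3}*n\big)(y)$, which is $O(r\log(2+t))$ in $L^1(B)$. Finally, if $|\zeta_0|\le1$ is supported in $B$, then $k_1(-\,\cdot)*\zeta_0$ has Lipschitz constant $O(\log(2+t))$. By \eqref{nconv} and duality, $\|k_1*(n-n_\infty)\|_{L^1(B)}\les_B r\log(2+t)$.
\end{proof}

\begin{proof}[Proof of \eqref{T1f}]
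The sets $\cK_R:=\{(x,v):|x|,|v|,\Omega(v)\le R\}$ exhaust $\R^6$ up to a null set. Fix $R$, and choose $T$ so that $R(3+\log t)/t<t^{-1/2}$ for $t\ge T$. Let $(x,v)\in\cK_R$, and recall \eqref{terminal}. We claim that for $T\le t\le\tau$,
\begin{equation}\label{trap}
|p_\tau(t)-\log(t)F_\infty(v)+x|\le\int_t^\tau\omega(t',v)\frac{dt'}{t'},\qquad|q_\tau(t)-v|\le\frac{R(3+\log t)}t .
\end{equation}
Suppose that $|q_\tau(t')-v|\le t'^{-1/2}$ for $t'\in[t,\tau]$. The equation for $p$ gives the first bound on that interval, so $|p_\tau(t')|\le R(2+\log t')$. The equation for $q$ then gives the second bound, which strictly improves the supposition. A continuity argument, backward from $\tau$, proves \eqref{trap}.

Define
\[
c_\tau(t):=\lambda\,I(|g||\nabla g|)(t,q_\tau(t)),\qquad\Lambda_\tau:=\int_T^\tau t^{-7/4}c_\tau(t)\,dt .
\]
The measure-preserving map $(x,v)\mapsto(q_\tau(t),p_\tau(t))$ sends $\cK_R$ into $\{|q|\le R+1,\ |p|\le R(2+\log t)\}$. Therefore
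\[
\iint_{\cK_R}c_\tau(t)\,dxdv\les_R(2+\log t)^3\|g\|_2\|\nabla g\|_2\les(2+\log t)^3t^{1/2}.
\]
So $\Lambda_\tau$ is bounded in $L^1(\cK_R)$, uniformly in $\tau$.

For $\tau'\ge\tau$ we compare $(q_\tau,p_\tau)$ with $(q_{\tau'},p_{\tau'})$ on $[T,\tau]$. By \eqref{lip0}, \eqref{trap} and Lemma \ref{lem:compare} with $b=3/4$,
\[
|\delta q(T)|+|\delta p(T)|\le2e^{\Lambda_\tau+\Lambda_{\tau'}}\Big(2R\tau^{-1/4}(3+\log\tau)+\int_\tau^\infty\omega(t,v)\frac{dt}t\Big).
\]
The last factor tends to zero pointwise on $\cK_R$. By Chebyshev's inequality for $\Lambda_\tau+\Lambda_{\tau'}$, the right side tends to zero in measure, uniformly in $\tau'$. Since $f(T)$ is Lipschitz, \eqref{pullback} shows that $\tg(\tau)$ is Cauchy in measure on $\cK_R$. Finally, $\tg(\tau)$ has the same $L^2$ and $L^\infty$ norms as $f_0$. This gives \eqref{T1f}, with $f_\infty\in L^2\cap L^\infty$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:large}]
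Let $\cG:=\{z:v_\infty(z)\notin\cS\}$. By Proposition \ref{prop:ac} and Lemma \ref{lem:omega}, $\Omega(v_\infty)<\infty$ for $\mu$-almost every $z\in\cG$. By Corollary \ref{cor:vel}, for almost every such $z$ and all large $t$,
\[
\Big|\frac d{dt}\big(\log(t)F_\infty(v_\infty)-p\big)\Big|\le\frac{\omega(t,v_\infty)}t .
\]
Hence $\log(t)F_\infty(v_\infty)-p(t)$ has a limit $x_\infty(z)$. In particular, $p=O(\log t)$ and $\dot X=q+p/t=v_\infty+O(t^{-1}\log t)$, with constants depending on $z$.

The measure $\tg^2(t)\,dxdv$ is the image of $\mu$ under
\[
W_t:=\big(\log(t)F_\infty(\dot X(t))-p(t),\ \dot X(t)\big).
\]
We show that $W_t\to(x_\infty,v_\infty)$ in $\mu$-measure on $\cG$. Once $|\dot X-v_\infty|\le t^{-1/2}$, comparison with $\cF(t,\dot X)$ gives
\[
\log(t)\,|F_\infty(\dot X)-F_\infty(v_\infty)|\le\log(t)\,\omega(t,v_\infty)+\log(t)\,\omega(t,\dot X).
\]
The first term tends to zero in $\mu$-measure on $\cG$, by Lemma \ref{lem:omega} and Proposition \ref{prop:ac}. For the second, let $E_{R,t}=\{|\dot X|\le R,\ |p|\le R\log t\}$. By volume preservation and Lemma \ref{lem:omega}, its $\mu$-integral over $E_{R,t}$ is $O_R(t^{-1/2}\log^5(2+t))$. Also $\limsup_t\mu(\cG\setminus E_{R,t})\to0$ as $R\to\infty$. This proves the convergence of $W_t$.

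Let $\zeta\in C_c(\R^6)$, and let $\mathcal O$ be an open set containing $\cS$. For $z\notin\cG$ we have $\dot X(t)\in\mathcal O$ eventually, so
\[
\limsup_{t\to\infty}\int_{\R^6\setminus\cG}|\zeta(W_t)|\,d\mu\le\|f_0\|_\infty^2\iint_{v\in\mathcal O}|\zeta|\,dxdv .
\]
Since $\cS$ has Lebesgue measure zero, the right side can be made arbitrarily small. Together with \eqref{T1f}, this gives
\[
\iint\zeta f_\infty^2\,dxdv=\int_\cG\zeta(x_\infty,v_\infty)\,d\mu .
\]
Taking the marginal in $v$ proves \eqref{T1rho}. In particular, $\|f_\infty\|_2^2=\|f_0\|_2^2-\rho_\infty(\cS)$. Since $\tg(t)$ has norm $\|f_0\|_2$ and converges weakly to $f_\infty$ in $L^2$, it converges strongly exactly when $\rho_\infty(\cS)=0$.
\end{proof}

\section{Global well-posedness and decay estimates for a small mass or symmetric data}\label{sec:dec}
From now on $\lambda,\kappa\in\R$.

\begin{proposition}\label{prop:decay}
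Under the assumptions of Theorem \ref{thm:uniform}, the solution is global and
\begin{equation}\label{Edecay}
\|\nabla\phi(t)\|_\infty\les(1+t)^{-2}.
\end{equation}
\end{proposition}
\begin{proof}[Proof in case {\rm(a)}]
Here constants depend only on $A,\lambda,\kappa$. Let $\mathcal M=\|f_0\|_2^2\les1$. Assume on $[0,T]$ the bootstrap bound
\begin{equation}\label{boot}
\|\nabla u(t)\|_2+\|Gu(t)\|_2\le2A(1+t)^{1/10}.
\end{equation}
Then $\|F(t)\|_\infty\les(1+t)^{-9/5}$ by \eqref{Fbound}. Since $\dot p=tF(t,X)$, we get
\[
|\dot X(t)-v_0|\les1,\qquad|p(t)+x_0|\le C(1+t)^{1/5}.
\]
The first bound gives $\|\rho(t)\|_\infty\les1$. The second gives $f_0^2(z)\le\Phi_t(p(t;z))$, where
\[
\Phi_t(p):=A^2\sup_{|x_0+p|\le C(1+t)^{1/5}}\la x_0\ra^{-8},\qquad\|\Phi_t\|_1\les(1+t)^{3/5}.
\]

Let $1\le t\le T$, $0<r\le1$ and $\tau=\min\{t,r^{-5/4}\}$. Integrating $\ddot X=F$ from $\tau$ to $t$ gives
\[
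\big|q(t)-\dot X(\tau)+p(\tau)/t\big|\le\int_\tau^t\|F\|_\infty\les r .
\]
Thus, for given $p(\tau)$, the condition $q(t)\in B(y,r)$ confines $\dot X(\tau)$ to a ball of radius $Cr$. Integrating in the variables $(p(\tau),\dot X(\tau))$, we obtain
\[
\int_{B(y,r)}m(t)\les r^3\tau^{3/5}\le r^{9/4}.
\]
The total mass of $m(t)$ is $\mathcal M$. Consequently,
\[
|\nabla\varphi(t,y)|\le2\int_0^\infty\Big(\int_{B(y,r)}m(t)\Big)\frac{dr}{r^3}\les\int_0^\infty\min\{r^{9/4},\mathcal M\}\frac{dr}{r^3}\les\mathcal M^{1/9}.
\]
For $t\le1$ the same computation applies to the bounded density $\rho$. So $\|\nabla\phi(t)\|_\infty\les\mathcal M^{1/9}(1+t)^{-2}$ on $[0,T]$. Since $\mathcal M^{1/9}\|u_0\|_2\les\varepsilon^{2/9}$, estimate \eqref{G1} gives
\[
\|\nabla u(t)\|_2+\|Gu(t)\|_2\le A+C\varepsilon^{2/9}\log(1+t).
\]
For small $\varepsilon$ this strictly improves \eqref{boot}. Continuity and the continuation criterion finish the proof.
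\end{proof}

\begin{proof}[Proof in case {\rm(b)}]
As in the theory of symmetric plasmas \cite{Horst,Pan}, we use that the force points outward. By uniqueness, $\rho$ and $|u|^2$ are radial. Let $x_0\times v_0\ne0$, and let $v_0^\perp$ be the component of $v_0$ orthogonal to $x_0$. The trajectory avoids the origin, by conservation of angular momentum. By Newton's theorem, $\ddot X=c(t)X$ with $c\ge0$. The component of $X$ in the direction of $v_0^\perp$ solves the same equation, with initial value $0$ and initial slope $|v_0^\perp|$. Hence $|X(t)|\ge t|v_0^\perp|$. Using Newton's theorem again, and then \eqref{data},
\[
|\nabla\phi(t,x)|=\frac{|\kappa|}{|x|^2}\,\mu\{|X(t)|\le|x|\}\le\frac{|\kappa|}{|x|^2}\,\mu\Big\{|v_0^\perp|\le\frac{|x|}t\Big\}\les t^{-2}.
\]
The local theory bounds $\nabla\phi$ near $t=0$. So \eqref{Edecay} holds throughout the lifespan, and \eqref{G1} gives global existence.
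\end{proof}

\begin{corollary}\label{cor:bounds}
For $t\ge1$ and all $z$,
\begin{equation}\label{logs}
\|g\|_{H^2}+\|\cF\|_{W^{1,\infty}}+|p(t)+x_0|+\|\nabla\varphi\|_\infty+\|\nabla^2\varphi\|_3+t^2\|\partial_t\varphi\|_\infty\lessapprox1 .
\end{equation}
\end{corollary}
\begin{proof}
Estimate \eqref{Edecay} bounds $\nabla\varphi$, and with \eqref{G1} it gives $\|\nabla g\|_2\lessapprox1$. By \eqref{Fbound} and \eqref{char}, $\|\cF\|_\infty\lessapprox1$ and $|p+x_0|\lessapprox1$.

Let $j(t,y)dy$ be the image of $(1+|p|)\mu$ under $q(t)$. Since $f_0^2\les\la x_0\ra^{-8}\la v_0\ra^{-8}$ and $z\mapsto(q,p)$ preserves volume, $\|j\|_{L^1\cap L^\infty}\lessapprox1$. Thus $\|\nabla^2\varphi\|_3\les\|m\|_3\lessapprox1$. Differentiating $\varphi(t,y)=\int V(y-q)\,d\mu$ gives $t^2|\partial_t\varphi|\le Ij\lessapprox1$.

Now $\|\rho\|_3=t^{-2}\|m\|_3$ and $\|u\|_6\les t^{-1}\|\nabla g\|_2$. So \eqref{G2} gives $\|g\|_{H^2}\lessapprox1$. Finally, \eqref{lip0} and Hardy's inequality give $\|\nabla\cF\|_\infty\les\|\nabla g\|_2\|\nabla^2g\|_2\lessapprox1$.
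\end{proof}

\section{Modified scattering for a small mass or symmetric data}\label{sec:unif}
We now prove Theorem \ref{thm:uniform}. By \eqref{logs}, $v_\infty=\lim\dot X$ exists and $\int|q(t)-v_\infty|\,d\mu\lessapprox t^{-1}$. Define $\rho_\infty$ and $\varphi_\infty$ as in Section \ref{sec:rep}. As in Corollary \ref{cor:vel}, $\varphi(t)\to\varphi_\infty$ in $L^1_{\rm loc}$.

\subsection{Asymptotics of \eqref{hartree}}
This step follows \cite[Section 4]{HX}. The bound on $\partial_t\varphi$ gives $\|\varphi(t)-\varphi_\infty\|_\infty\lessapprox t^{-1}$. Hence there is a real $\ell\in L^\infty$ with
\[
\|\theta(t)-\log(t)\varphi_\infty-\ell\|_\infty\lessapprox t^{-1}.
\]
Since $\partial_th=-it^{-2}e^{-i\kappa\theta}\Delta g$, estimate \eqref{logs} gives $\|\partial_th\|_2\lessapprox t^{-2}$. It also gives
\[
\|h\|_{H^2}\les\|g\|_{H^2}\big(1+\|\nabla\theta\|_\infty^2+\|\nabla^2\theta\|_3\big)\lessapprox1 .
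\]
Apply the inequalities $\|w\|_{H^1}\les\|w\|_2^{1/2}\|w\|_{H^2}^{1/2}$ and $\|w\|_\infty\les\|w\|_2^{1/4}\|w\|_{H^2}^{3/4}$ to $w=h(t')-h(t)$, where $t\le t'\le2t$. Summing dyadically, we find $h_+\in H^1\cap L^\infty$ with
\[
\|h(t)-h_+\|_{H^1}\lessapprox t^{-1/2},\qquad\|h(t)-h_+\|_\infty\lessapprox t^{-1/4}.
\]
This proves the second estimate in \eqref{T2}, with $h_\infty:=e^{i\kappa\ell}h_+$.

To see that $h_\infty\in H^1$, note that $t^2\nabla\partial_t\varphi$ is a singular integral of a vector field bounded by $j$. Thus $\|\nabla\partial_t\varphi\|_2\lessapprox t^{-2}$, and $\nabla\ell\in L^2$. Hardy's inequality also gives $F_\infty\in L^\infty$ and
\begin{equation}\label{Fconv}
\|\cF(t)-F_\infty\|_\infty\les\|h(t)-h_+\|_{H^1}\big(\|h(t)\|_{H^1}+\|h_+\|_{H^1}\big)\lessapprox t^{-1/2}.
\end{equation}

\subsection{Asymptotics of \eqref{vlasov}}
By \eqref{terminal} and \eqref{logs}, $\tg(t,x,v)=f_0(x_0,v_0)$ for some point with $|x_0-x|\lessapprox1$. So for large $t$,
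\begin{equation}\label{tail}
|\tg(t,x,v)|\les\la x\ra^{-4}\les t^{-1/2}\qquad\text{if }|x|\ge\tfrac12t^{1/8}.
\end{equation}

Let $\tau\le\tau'\le2\tau$ and $|x|\le\tau^{1/8}$; in this paragraph $\lessapprox$ allows powers of $\log(2+\tau)$. On $[\tau,\tau']$ we have $|p_{\tau'}|\lessapprox\tau^{1/8}$, hence $|q_{\tau'}-v|\lessapprox\tau^{-7/8}$. By \eqref{logs} and \eqref{Fconv}, $|\cF(t,q_{\tau'})-F_\infty(v)|\lessapprox\tau^{-1/2}$ there. The difference of $(q_\tau,p_\tau)$ and $(q_{\tau'},p_{\tau'})$ therefore satisfies
\[
|\delta q(\tau)|\lessapprox\tau^{-7/8},\qquad|\delta p(\tau)|\lessapprox\tau^{-1/2}.
\]
We apply Lemma \ref{lem:compare} with $T=1$, $b=1/4$ and $c=\|\nabla\cF\|_\infty$. Since $f(1)$ is Lipschitz, \eqref{pullback} gives
\[
|\tg(\tau,x,v)-\tg(\tau',x,v)|\lessapprox\tau^{-1/2}.
\]
By \eqref{tail}, this holds for all $x$. Dyadic summation proves the first estimate in \eqref{T2}.

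It remains to identify $\rho_\infty$. For $0\le\zeta\in C_c(\R^3)$,
\[
\iint\zeta(v)\tg^2(t)\,dxdv=\int\zeta(\dot X(t))\,d\mu\to\int\zeta\,d\rho_\infty .
\]
By \eqref{tail}, the region $|x|\ge t^{1/8}$ contributes $o(1)$. In the remaining region we can replace $\tg$ by $f_\infty$, with an error $\lessapprox t^{3/8-1/2}$. Monotone convergence now gives $\iint\zeta f_\infty^2\,dxdv=\int\zeta\,d\rho_\infty$. Hence $f_\infty\in L^2$ and $\rho_\infty=\int f_\infty^2dx$. This completes the proof of Theorem \ref{thm:uniform}. \qed

\end{document}
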